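\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\def\oo{\mathfrak{o}}
\def\mm{\mathfrak{m}}
\def\XX{\mathfrak{X}}
\def\CC{\mathbf{C}}
\def\OO{\mathscr{O}}
\def\tX{\widetilde{X}}
\def\tU{\widetilde{U}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cG{\mathcal{G}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\BB{\mathbb{B}}
\def\TT{\mathbb{T}}
\def\proet{\textnormal{pro\'et}}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
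\newtheorem{para}[theorem]{}
\numberwithin{equation}{theorem}

\title{A $p$-adic Narasimhan--Seshadri--Simpson theorem in positive degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective curve of genus at least two over a complete algebraically closed extension of $\mathbb{Q}_p$. We show that the Harder--Narasimhan slopes of a Higgs bundle on $X$ govern the cohomology of the associated generalized representation on the universal pro-finite-\'etale cover. If the slopes are positive, the generalized representation is acyclic and generated by its sections; if they are negative, it has no sections. We then prove that taking sections is an exact and fully faithful functor from Higgs bundles with positive slopes to unitary Banach representations of the fundamental group, and that it identifies Dolbeault cohomology with group cohomology. Nothing is assumed about the reduction of the bundle or the size of the Higgs field. We deduce that a Higgs bundle is semistable if and only if it has reductions, on finite \'etale covers, that are arbitrarily close to being strongly semistable.
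\end{abstract}
\maketitle

\section{Introduction}

\begin{para}
On a compact Riemann surface, stability decides which bundles come from the fundamental group. This was proved by Narasimhan and Seshadri \cite{NS} for vector bundles, and is part of Simpson's correspondence \cite{Sim} for Higgs bundles. The $p$-adic theory began with two constructions. Deninger and Werner \cite{DW} attached a representation to each vector bundle with potentially strongly semistable reduction of degree zero. Faltings \cite{Fal} matched Higgs bundles with \emph{generalized representations}, a category containing the continuous representations of the fundamental group; see also \cite{AGT,Heu}. Xu \cite{Xu} proved that the two constructions are compatible, that the functor of Deninger and Werner is fully faithful, and that the cohomology of the resulting representations has a Hodge--Tate filtration. Extensions of these results are given in \cite{Wur,Xu2}, and bundles of nonzero slope with strongly semistable reduction are treated in \cite{DW2}.
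\end{para}

\begin{para}\label{question}
These constructions of representations start from a hypothesis on the reduction of a model. One would like to start from semistability on the curve itself. Deninger and Werner asked whether every semistable vector bundle of degree zero over $\mathbb{C}_p$ has potentially strongly semistable reduction, and Faltings asked whether every semistable Higgs bundle of degree zero comes from a finite-dimensional representation. The answers are positive in rank one, and the locus of representations is open \cite{HX}. Xu and Zhu \cite{XZ} recently treated Higgs bundles of rank two with nonzero nilpotent field, for a suitable lifting of the curve. They list the general question as open; a negative answer was put forward in the preprint \cite{And}. Over fields larger than $\mathbb{C}_p$, the expected statement can fail already in rank one \cite[\S 1.1]{Heu}.

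In this article we show that semistability does govern the relation with the fundamental group as soon as the slope is not zero. This holds in every rank and over every base field. The representations that occur are infinite-dimensional.
\end{para}

\begin{para}
Let $\CC$ be a complete algebraically closed extension of $\mathbb{Q}_p$, let $X$ be a connected smooth projective curve of genus $g\ge2$ over $\CC$, and let $\Pi$ be its \'etale fundamental group. The limit $\tX$ of the connected pointed finite \'etale covers of $X$ is a perfectoid space. A generalized representation, which we call a \emph{$v$-bundle}, is a vector bundle on $\tX$ with a continuous equivariant action of $\Pi$. The $p$-adic Simpson correspondence attaches to a $v$-bundle $V$ a Higgs bundle $(E,\theta)$ on $X$ (\ref{simpson}). We write $\mu_{\min}(V)$ and $\mu_{\max}(V)$ for the extreme Harder--Narasimhan slopes of the Higgs bundle $(E,\theta)$, and we say that $V$ is \emph{positive} if $\mu_{\min}(V)>0$. The space
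\begin{equation}
\BB(V)=\rH^0(\tX,V)
\end{equation}
is a unitary Banach representation of $\Pi$, that is, a Banach space over $\CC$ with a continuous action preserving a norm. If $V$ comes from a finite-dimensional representation $\rho$, then $\BB(V)=\rho$. Thus $\BB$ extends the functor of Deninger and Werner.
\end{para}

\begin{theorem}[cf.\ \ref{vanishing}, \ref{converse}]\label{A}
Let $V$ be a nonzero $v$-bundle on $X$.

\textnormal{(i)} If $\mu_{\min}(V)>0$, then $\rH^1(\tX,V)=0$ and $V$ is generated by $\BB(V)$.

\textnormal{(ii)} If $\mu_{\max}(V)<0$, then $\rH^0(\tX,V)=0$.

\textnormal{(iii)} If $\mu_{\max}(V)>0$, then $\rH^0(\tX,V)\ne0$. If $\mu_{\min}(V)<0$, then $\rH^1(\tX,V)\neq0$.
\end{theorem}

So $v$-bundles behave on $\tX$ as vector bundles do on the Fargues--Fontaine curve \cite{FF}. The genus does not appear in the statement, although for a vector bundle of slope less than $g-1$ the dimension of $\rH^1$ grows linearly on finite covers. Note also that the vector bundle $E$ underlying a positive Higgs bundle may have quotients of negative degree.

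\begin{theorem}[cf.\ \ref{cohomology}, \ref{ff}]\label{B}
The functor $\BB$ from positive $v$-bundles to unitary Banach representations of $\Pi$ is exact and fully faithful. If $V$ is positive and $(E,\theta)$ is its Higgs bundle, there are natural isomorphisms
\begin{equation}
\rH^i_{\cont}(\Pi,\BB(V))\simeq\mathbb{H}^i(X,E\xrightarrow{\theta}E\otimes\Omega^1_X).
\end{equation}
\end{theorem}

Every semistable Higgs bundle of positive degree is therefore determined by an actual linear representation of $\Pi$. A twist gives a statement in degree zero.

\begin{coro}
Let $x\in X(\CC)$. The functor $V\mapsto\BB(V(x))$ embeds the category of all semistable Higgs bundles of degree zero, exactly and fully faithfully, in the category of unitary Banach representations of $\Pi$. It takes the bundle of a finite-dimensional representation $\rho$ to $\rho\otimes\BB(\OO(x))$.
\end{coro}

We also obtain a positive answer to the question of Deninger and Werner up to an arbitrarily small error. In \ref{defect} we attach to each reduction of $V$ on a finite \'etale cover a nonnegative number, its \emph{instability}, which vanishes exactly when the reduction is strongly semistable.

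\begin{theorem}[cf.\ \ref{approx}, \ref{quotient}]\label{C}
\textnormal{(i)} A $v$-bundle is semistable if and only if it has reductions of arbitrarily small instability.

\textnormal{(ii)} Every ample vector bundle on $X$ is a quotient of a vector bundle that comes from a finite-dimensional representation of $\Pi$.
\end{theorem}

Part (i) is analogous to the existence of approximate Hermite--Einstein metrics on semistable complex Higgs bundles \cite{LZ}. Related questions on semipositive metrics are studied in \cite{Zh}. The questions of \ref{question} concern slope exactly zero and instability exactly zero. We do not decide them.

\begin{para}
We describe the proofs. Suppose $\deg V>0$. Since Frobenius is surjective on $\OO^+_{\tX}/p$, the Riemann--Roch theorem gives every lattice in $V$ many sections modulo a small power $p^\delta$, where $\delta$ does not depend on the lattice. Adjoining these sections, divided by $p^{\delta/2}$, enlarges the lattice and creates no new cohomology. An energy increases by a definite amount at each step, so the lattices cannot stay bounded. We show that the directions in which they grow form a subbundle of $V$, and that this subbundle is acyclic. The method is inspired by Langton's elementary modifications \cite{La} and by the arguments of Donaldson and Uhlenbeck--Yau \cite{Do,UY}.

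Full faithfulness says that a continuous equivariant $\CC$-linear map between spaces of sections is automatically $\OO_{\tX}$-linear. Fontaine proved a statement of this kind for Galois groups of $p$-adic fields \cite{Fo}. Our proof rests on the fact that multiplication by a differential form can be read off from the cup product with a class in $\rH^1(\Pi,\CC)$.
\end{para}

\begin{para}
Section \ref{prelim} fixes the notation and states the results that we quote. Section \ref{lattices} concerns lattices. In section \ref{algebraic} we prove an algebraicity criterion for subspaces of a fibre. Theorem \ref{A} and the comparison of cohomology are proved in section \ref{van}, full faithfulness in section \ref{full}, and Theorem \ref{C} in section \ref{red}.
\end{para}

\tableofcontents

\section{Notation and preliminaries}\label{prelim}

\begin{para}
Let $\oo$ be the valuation ring of $\CC$, $\mm$ its maximal ideal and $k$ its residue field. We normalize the valuation by $v(p)=1$, choose compatible powers $p^a$ for $a\in\mathbb{Q}$, and trivialize $\mathbb{Z}_p(1)$. An $\oo$-module is \emph{almost zero} if $\mm$ kills it.

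We regard $X$ as an adic space and put $\Omega=\Omega^1_X$. A \emph{level} is an open normal subgroup $H$ of $\Pi$. We denote by $X_H$ the corresponding cover and put $n_H=[\Pi:H]$. Whatever we prove for $X$ applies to $X_H$, which has the same universal cover. A \emph{model of level $H$} is a semistable formal model $\XX$ of $X_H$ over $\oo$ whose special fibre $\XX_k$ has smooth components. Models are projective, and they are cofinal among all formal models \cite{BL}.
\end{para}

\begin{para}\label{facts}
The space $\tX\sim\varprojlim X_H$ is perfectoid and is a pro-\'etale $\Pi$-torsor over $X$ \cite[\S 5]{B+}. It has a basis of \emph{standard} opens. These are affinoid perfectoid opens $\tU$, equal to the preimage of an affinoid $U$ of some $X_H$, such that $\OO^+(\tU)$ is the $p$-adic completion of $\varinjlim_{H'}\OO^+(U\times_{X_H}X_{H'})$. Sheaves on $\tX$ are taken in the analytic topology. We write $\OO$, $\OO^+$ for the structure sheaves and $\rH^i(\cF)$ for $\rH^i(\tX,\cF)$. We use the following facts.

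\smallskip
(a) For $a>0$, the ringed space $(\tX,\OO^+/p^a)$ is the limit of the schemes $\XX/p^a$, where $\XX$ runs through the models of all levels (cf.\ \cite[2.22]{Sch1}). Hence finitely presented $\OO^+/p^a$-modules, their sections and their morphisms descend to models. In particular $\rH^0(\OO^+/p^a)=\oo/p^a$ and $\rH^0(\OO)=\CC$.

(b) The spaces $\tX$ and $X_H$ are spectral of dimension one. Their cohomology with coefficients in any abelian sheaf therefore vanishes in degrees $\ge2$ \cite[0A3G]{St}, and $\rH^1$ is right exact.

(c) \emph{If an $\OO^+/p^a$-module $\cF$ is generated by finitely many global sections, then $\rH^1(\cF)$ is almost zero.} By (b) and d\'evissage it is enough to treat $\cF=\OO^+/p$. Its analytic and \'etale cohomology are almost isomorphic \cite[7.13]{Sch1}. By the primitive comparison theorem \cite[5.1]{Sch2}, its \'etale $\rH^1$ is almost isomorphic to $\varinjlim_H\rH^1(H,\mathbb{F}_p)\otimes\oo/p=0$.

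(d) If $q$ is a power of $p$, the map $t\mapsto t^q$ is an isomorphism $\OO^+/p^{1/q}\to\OO^+/p$.

(e) A function on a standard open that vanishes at all $\CC$-points is zero. A nonzero function on a connected affinoid of $X_H$ is not a zero divisor in $\OO$. Both statements follow by completion from estimates at finite level, where the supremum norm is attained at a $\CC$-point and also on the Shilov boundary.
\end{para}

\begin{para}\label{sen}
A \emph{$v$-bundle} is a finite locally free module over the completed structure sheaf of $X_{\proet}$. By \cite[3.5.8]{KL}, it is the same thing as a vector bundle on $\tX$ with a continuous equivariant $\Pi$-action. Vector bundles on $X$ and continuous finite-dimensional representations of $\Pi$ define $v$-bundles, which we denote by the same letters. Subbundles always have locally free quotients.

Every $v$-bundle $V$ has a \emph{canonical Higgs field} $\theta_V:V\to V\otimes\Omega$, due to Pan and Rodr\'iguez Camargo (\cite{RC}, \cite[\S 4]{Heu}). It is functorial and compatible with tensor products. It vanishes if and only if $V$ is a vector bundle on $X$. It is computed by the local correspondence of Faltings (\cite{Fal}, \cite[\S 4]{Heu}), as follows. \'Etale locally on $X$ there are a toric coordinate $u$, a vector bundle $M$ and a small endomorphism $\vartheta$ of $M$ such that, over the tower obtained by adjoining the $p$-power roots of $u$,
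\begin{equation}\label{local}
V=M\otimes\OO,\qquad\gamma(m\otimes t)=\exp([u](\gamma)\vartheta)m\otimes\gamma t,\qquad\theta_V=\pm\vartheta\otimes\dlog u.
\end{equation}
Here $[u]$ is the Kummer cocycle of $u$, with values in $\mathbb{Z}_p$. It follows that $\Ker\theta_V$ is a subbundle of $V$ and is a vector bundle on $X$.

Let $\TT$ be the circle $|u|=1$. The local correspondence provides a constant $a_0$ such that every $v$-bundle on $\TT$ with an $\OO^+$-lattice that is trivial modulo $p^{a_0}$ has the form \eqref{local} on $\TT$ itself. We call such a $v$-bundle \emph{small}.
\end{para}

\begin{para}\label{HT}
For a smooth affinoid curve $U$ there is a functorial $\OO(U)$-linear isomorphism $\HT:\rH^1(U_{\proet},\widehat\OO)\to\Omega(U)$, which sends $[u]$ to $\dlog u$ for every unit $u$. The induced map $\HT:\Hom_{\cont}(\Pi,\CC)\to\rH^0(X,\Omega)$ is surjective \cite[\S 3]{Sch3}. A continuous character $\chi:\Pi\to1+\mm$ has $\theta_\chi=\pm\HT(\log\chi)$. Hence every regular form is the canonical Higgs field of a character, and every $v$-bundle of rank one is of the form $D\otimes\chi$ with $D$ a line bundle on $X$ (cf.\ \cite{Heu2}).
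\end{para}

\begin{theorem}[{\cite{Fal}, \cite[\S\S 1.1--1.2]{Heu}}]\label{simpson}
A lifting of $X$ to $\mathrm{B}^+_{\mathrm{dR}}/\xi^2$ and an exponential for $\CC$ determine an exact tensor equivalence, with exact quasi-inverse, between $v$-bundles and Higgs bundles on $X$. It takes a vector bundle $E$ to $(E,0)$. If $V$ corresponds to $(E,\theta)$, there are natural isomorphisms $\rH^i(X_{\proet},V)\simeq\mathbb{H}^i(X,E\to E\otimes\Omega)$.
\end{theorem}

\begin{para}\label{degree}
We fix these choices, and define degrees, slopes and semistability of $v$-bundles through the associated Higgs bundles. Characters $\Pi\to1+\mm$ have degree zero, because they form a divisible group. So if $\det V=D\otimes\chi$, then $\deg V=\deg D$ and $\det V\simeq D$ on $\tX$. In particular these notions do not depend on the choices. A $v$-bundle is positive if and only if all its nonzero quotients have positive degree. The Harder--Narasimhan filtration is canonical, so Galois descent shows that pullback to $X_H$ multiplies all slopes by $n_H$.
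\end{para}

\begin{para}\label{gauss}
Let $F$ be the completion of $\CC(u)$ for the Gauss norm, that is, the completed residue field at the Gauss point of $\TT$. Let $G_F$ be its absolute Galois group and $\mathbf{F}$ the completion of its algebraic closure. By partial fractions, $F$ has an orthonormal basis over $\CC$; so does every finite-dimensional $\CC$-subspace of $F$. The completion $F_\infty$ of $F(u^{1/p^\infty})$ is perfectoid and has the orthonormal basis $(u^a)$ over $F$, where $a\in\mathbb{Z}[1/p]\cap[0,1)$.

We recall Ax's lemma \cite{Ax}. Let $F'$ be a complete valued extension of $\mathbb{Q}_p$ and $t$ an element of its completed algebraic closure. If $|\gamma t-t|\le\varepsilon$ for all $\gamma\in G_{F'}$, with $\varepsilon>0$, then $t$ lies within $|p|^{-2}\varepsilon$ of $F'$. In particular the invariants of $G_{F'}$ are $F'$.
\end{para}

\section{Lattices on the universal cover}\label{lattices}

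\begin{para}
Let $V$ be a vector bundle on $\tX$. A \emph{lattice} in $V$ is an $\OO^+$-submodule $\cV$ of finite type with $\cV[1/p]=V$. Lattices are locally free, since each stalk of $\OO^+$ is an extension of a valuation ring by an ideal on which $p$ is invertible. Finite sums of lattices are lattices. The image of a lattice in a quotient bundle is a lattice, hence so is its intersection with a subbundle. Any two lattices are commensurable, since $\tX$ is quasi-compact. A lattice defines a norm on the fibre $V_z$ at every point $z$ of rank one, with unit ball $\cV_z$, and a supremum norm $\|\cdot\|$ on $\rH^0(V)$, with unit ball $\rH^0(\cV)$.

Lattices exist. Indeed, let $\cV_1$ and $\cV_2$ be lattices over quasi-compact opens $U_1$ and $U_2$, with $\cV_2$ free. On $U_1\cap U_2$ we have $p^a\cV_2\subset\cV_1\subset p^{-a}\cV_2$ for some $a$. By \ref{facts}(a) and the extension theorem for quasi-coherent submodules of finite type \cite[01PF]{St}, the submodule $\cV_1/p^a\cV_2$ of $p^{-a}\cV_2/p^a\cV_2$ extends to a submodule of finite type over $U_2$. So $\cV_1$ extends to $U_1\cup U_2$, and we conclude by induction.

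If $V$ is a $v$-bundle, every lattice has open stabilizer, so the sum of its translates is a $\Pi$-stable lattice. Its norm makes $\BB(V)$ a unitary Banach representation.
\end{para}

\begin{lemma}\label{lift}
Let $\cV$ be a lattice and $P=\rH^1(\cV)$.

\textnormal{(i)} If $p^aP\subset p^bP$ with $0\le a<b$, then $p^aP$ is almost zero.

\textnormal{(ii)} Suppose that $\cV/p^a$ is generated by $n$ global sections for some $a>0$. Then $P$ is almost zero. For $b>0$, every global section of $\cV/p^b$ is congruent modulo $p^{b/2}$ to a global section of $\cV$. In particular $\cV$ is generated by $n$ global sections.
\end{lemma}

\begin{proof}
(i) Cover $\tX$ by finitely many standard opens on which $\cV$ is free, and let $P_0$ be the first \v{C}ech cohomology group. It is derived $p$-complete, being the cohomology of a complex of $p$-complete modules. It is a submodule of $P$ containing $\mm P$, because $\OO^+$ is almost acyclic on affinoid perfectoids. So $p^aP_0\subset p^cP_0$ for $a<c<b$. The derived Nakayama lemma gives $p^aP_0=0$.

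(ii) The module $P/p^aP\subset\rH^1(\cV/p^a)$ is almost zero by \ref{facts}(c). So $p^\varepsilon P\subset p^aP$ for all $\varepsilon>0$, and $P$ is almost zero by (i). If $s\in\rH^0(\cV/p^b)$, then $p^{b/2}s$ lifts to some $t\in\rH^0(\cV)$, and $p^{-b/2}t$ is the required section.
\end{proof}

\begin{coro}\label{serre}
Let $V$ be a vector bundle on $\tX$ and $L$ an ample line bundle on $X$. For $m\gg0$, the bundle $V\otimes L^m$ is generated by finitely many global sections, $\rH^1(V\otimes L^m)=0$, and $V$ is a subbundle of a finite sum of copies of $L^m$.
\end{coro}

\begin{proof}
Choose a lattice $\cV$ and descend $\cV/p$ to a model. There is a line bundle $\mathcal{A}$ on this model such that $(\cV\otimes\mathcal{A})/p$ is generated by global sections. Let $A$ be its generic fibre. Then $V\otimes A$ is generated by global sections by \ref{lift}(ii), and so is $A^{-1}\otimes L^m$ for $m\gg0$. This proves the first assertion. The second follows from \ref{lift}(ii), applied to a lattice generated by global sections. The third is the first for $V^\vee$.
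\end{proof}

\begin{lemma}\label{smallN}
For every $\varepsilon>0$ there are a level $H$ and a line bundle $N$ on $X_H$ such that $0<\deg N<\varepsilon n_H$ and $N$ is generated by two sections on $\tX$.
\end{lemma}

\begin{proof}
Let $L$ be a line bundle of degree $e>0$ on $X$ generated by two sections, and $\cL$ the lattice that they generate. Let $q>e/\varepsilon$ be a power of $p$. The isomorphism \ref{facts}(d) turns $\cL/p$ into an invertible $\OO^+/p^{1/q}$-module $\cN_0$ generated by two sections, with $\cN_0^{\otimes q}\simeq\cL/p^{1/q}$. Descend these data to a model $\XX$ of level $H$. Since $\XX$ is a curve, $\cN_0$ lifts to a line bundle on $\XX$. Its generic fibre $N$ has degree $n_He/q$, and is generated by two sections on $\tX$ by \ref{lift}(ii).
\end{proof}

\begin{para}\label{adapted}
If $E$ is a vector bundle on $X$, every lattice in $E$ is the pullback of a vector bundle on a model extending $E$: local bases of the lattice can be approximated at a finite level.

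Let $\cV$ be a lattice in a $v$-bundle $V$, and fix an isomorphism $\det V\simeq D$ as in \ref{degree}. We say that a model $\XX$ of level $H$ is \emph{adapted} to $\cV$ if we are given a vector bundle $\cG$ on $\XX/p$ descending $\cV/p$, a line bundle $\mathcal{D}$ on $\XX$ extending $D$ and descending $\det\cV$, and a compatible isomorphism $\det\cG\simeq\mathcal{D}/p$. All sufficiently fine models are adapted. Summing over the components $Z$ of $\XX_k$, we have
\begin{equation}\label{total}
\textstyle\sum_Z\deg(\cG|Z)=n_H\deg V.
\end{equation}
Let $\cV'\supset\cV$ be a second lattice to which $\XX$ is adapted. Let $\varphi(Z)\ge0$ be the valuation of the map $\mathcal{D}\to\mathcal{D}'$ at the generic point of $Z$. Then
\begin{equation}\label{laplace}
\deg(\cG'|Z)-\deg(\cG|Z)=\Delta\varphi(Z):=\sum_{\nu}\frac{\varphi(Z_\nu)-\varphi(Z)}{\ell_\nu}.
\end{equation}
Here $\nu$ runs through the nodes on $Z$, the number $\ell_\nu$ is the thickness of $\nu$, and $Z_\nu$ is the other component through $\nu$. Indeed, after division by a constant of valuation $\varphi(Z)$, the map gives a rational section of $\mathcal{D}'\otimes\mathcal{D}^{-1}$ on $Z$. Its order at $\nu$ is the corresponding term of the sum, and it has no other zeros or poles. The operator $\Delta$ is symmetric.
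\end{para}

\section{An algebraicity criterion}\label{algebraic}

\begin{para}\label{point}
Let $V$ be a $v$-bundle and $x_0\in X(\CC)$. A basis of $V$ near a point of $\tX$ above $x_0$ is fixed modulo $p^{a_0}$ by some level $H$, and $X_H\to X$ splits near $x_0$. So $V$ has a lattice that is trivial modulo $p^{a_0}$ on a disc around $x_0$.

Let $f$ be a rational function on $X$ whose only pole is $x_0$, of order $e\ge1$. After multiplying $f$ by a small constant, the set $\{|f|\ge1\}$ is a disc with a coordinate $u$ such that $f=u^{-e}$, and $V$ is small on the circle $\TT=\{|u|=1\}$. Let $y$ be the Gauss point of this disc. It is the only point of $X$ above the Gauss point of $\mathbb{P}^1$, and its completed residue field is the field $F$ of \ref{gauss}. Put $L=f^*\OO(1)=\OO(ex_0)$, and let $\cL$ be the lattice in $L$ generated by the sections $1$ and $f$.

Let $Y\subset\tX$ be the fibre above $y$. It is a single $\Pi$-orbit. For a section $w$ of a bundle with a lattice, we put $\|w\|_Y=\sup_{z\in Y}|w(z)|$.

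In this section and the next, we only use models to which $f$ extends as a morphism to $\mathbb{P}^1_\oo$. A component $Z$ of such a model is \emph{horizontal} if it dominates $\mathbb{P}^1_k$, that is, if its generic point is the specialization of a point of $Y$. In that case $k(Z)\supset k(u)$ and $\deg(\cL|Z)=e[k(Z):k(u)]$. On the other components $\cL$ is trivial.
\end{para}

\begin{lemma}\label{max}
\textnormal{(i)} For $s\in\rH^0(L^m)$ we have $\|s\|=\|s\|_Y\in|\CC|$.

\textnormal{(ii)} For every vector bundle $W$ on $\tX$ with a lattice, there is a constant $c$ such that $\|w\|\le c\|w\|_Y$ for all $w\in\rH^0(W)$.
\end{lemma}

\begin{proof}
(i) Let $s\ne0$ be integral. Modulo a large power of $p$ it descends to a nonzero section on a model. As the special fibre is reduced, $\|s\|\in|\CC|$. So we may assume $\|s\|=1$. The reduction of $s$ is then a nonzero section on a connected curve, and it is constant on each non-horizontal component. It is therefore nonzero on some horizontal component.

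(ii) Embed $W$ in a sum of copies of $L^m$ by \ref{serre}.
\end{proof}

\begin{lemma}\label{away}
Let $\cF$ be an $\OO^+/p^a$-module whose stalks vanish on $Y$. Suppose that $\cF\otimes\cL^m$ is generated by finitely many global sections for some $m$. Then $\rH^1(\cF)$ is almost zero.
\end{lemma}

\begin{proof}
The support of $\cF$ is closed and does not meet $Y$. The set $Y$ is the intersection of the preimages in $\tX$ of the nonempty opens of $\mathbb{P}^1_k$. By compactness in the constructible topology, the support lies above finitely many closed points of $\mathbb{P}^1_k$. Some $\oo$-linear combination of $1$ and $f$ thus generates $\cL$ along the support. So $\cF\simeq\cF\otimes\cL^m$, and \ref{facts}(c) applies.
\end{proof}

\begin{lemma}\label{rational}
Let $h\in F$ and $m\ge0$. Suppose that for every $\varepsilon>0$ there are $s,t\in\rH^0(L^m)$ with $s\neq0$ and $\|t-hs\|_Y\le\varepsilon\|s\|_Y$. Then $h$ is a rational function on $X$.
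\end{lemma}

\begin{proof}
Suppose that it is not. Trivialize $L$ at $y$ by the section $1$. For $b\gg0$, the subspace
\[
N=\rH^0(X,L^b)+h\rH^0(X,L^b)\subset F
\]
has dimension $2(be+1-g)$. Choose an orthonormal basis $n_i=a_i+hb_i$ of $N$, with $a_i,b_i\in\rH^0(X,L^b)$. The reductions $\bar n_i$ span a subspace $\bar N\subset k(u)$ of the same dimension.

Take $s,t$ as in the statement, with $\|s\|_Y=1$ and $\varepsilon|b_i(y)|<1$ for all $i$. The sections $\sigma_i=a_is+b_it$ of $L^{m+b}$ satisfy $\|\sigma_i-n_is\|_Y<1$. By \ref{max}(i), the sections $s$ and $\sigma_i$ are integral. Descend their reductions to a model, and let $Z$ be a horizontal component on which $\bar s\neq0$. On $Z$ we have $\bar\sigma_i=\bar n_i\bar s$, so that $\bar N\bar s\subset\rH^0(Z,\cL^{m+b})$. The quotient of two nonzero elements of $\bar N$ thus has degree at most $(m+b)e[k(Z):k(u)]$ as a function on $Z$. It therefore has degree at most $(m+b)e$ as an element of $k(u)$.

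The nonzero elements of $\bar N$ have $\dim\bar N$ different orders at $u=0$. Hence $2(be+1-g)-1\le(m+b)e$, which is false for large $b$.
\end{proof}

\begin{prop}\label{line}
Let $W$ be a $v$-bundle that is small on $\TT$, equipped with a lattice. Let $(\ell_z\subset W_z)_{z\in Y}$ be a $\Pi$-stable family of lines. Suppose that for every $\varepsilon>0$ there is a nonzero $w\in\rH^0(W)$ such that
\begin{equation}\label{near}
\operatorname{dist}(w(z),\ell_z)\le\varepsilon\|w\|_Y\qquad\textnormal{for all }z\in Y.
\end{equation}
Then the $\ell_z$ are the fibres of a sub-$v$-bundle of $W$.
\end{prop}

\begin{proof}
\emph{The lines are stable under $\theta_W$.} Fix $z\in Y$ and an $F$-embedding of its residue field in $\mathbf{F}$. By \eqref{local}, $\ell_z$ defines a $G_F$-stable line in $M\otimes\mathbf{F}$. In a suitable basis of $M\otimes F$ it is spanned by a column vector $\mathbf{x}$ with first entry $1$. For $\gamma\in G_F$, acting on the entries, stability means that
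\[
\gamma\mathbf{x}=\frac{\exp(-[u](\gamma)\vartheta)\mathbf{x}}{(\exp(-[u](\gamma)\vartheta)\mathbf{x})_1}.
\]
So the entries of $\mathbf{x}$ are fixed by the kernel of $[u]$, and lie in $F_\infty$. Choose $\gamma_n$ with $[u](\gamma_n)=p^n$. Then $p^{-n}(\gamma_n\mathbf{x}-\mathbf{x})$ converges to $(\vartheta\mathbf{x})_1\mathbf{x}-\vartheta\mathbf{x}$. For fixed $a$, the coefficient of $u^a$ in $\gamma_n\mathbf{x}-\mathbf{x}$ is zero for large $n$. So the limit is zero, and $\mathbf{x}$ is an eigenvector of $\vartheta$.

Fix a nonzero regular form $\omega_0$ on $X$. We have shown that $\theta_W$ acts on $\ell_z$ by a form $h\omega_0$. By equivariance, $h$ lies in $F$ and does not depend on $z$.

\emph{The eigenvalue is a regular form.} By \ref{serre}, choose maps $\beta_1,\dots,\beta_n:W\to L^m$ on $\tX$ that embed $W$ as a subbundle. Choose also a nonzero map $\iota:\Omega\to L^{m'}$ on $X$. For $w$ as in \eqref{near}, put
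\[
s_i=\beta_i(w)\iota(\omega_0),\qquad t_i=(\beta_i\otimes\iota)(\theta_Ww).
\]
There is a constant $c$, independent of $w$ and $\varepsilon$, such that $\|t_i-hs_i\|_Y\le c\varepsilon\|w\|_Y$ for all $i$ and $\|w\|_Y\le c\|s_i\|_Y$ for some $i$. So $h$ is rational by \ref{rational}. The form $\omega=h\omega_0$ is a root of the characteristic polynomial of $\theta_W$, whose coefficients lie in the spaces $\rH^0(X,\Omega^{\otimes j})$. Hence $\omega$ is regular.

\emph{The line is rational.} Twisting $W$ by a character changes neither the bundle on $\tX$ nor its $\Pi$-stable subbundles. By \ref{HT} we may therefore assume $\omega=0$; smallness will not be used again. Then $\ell_z$ lies in the fibre of $E=\Ker\theta_W$, which is a vector bundle on $X$. Since $\ell_z$ is $G_F$-stable, it comes from a line $\ell\subset E\otimes F$, which does not depend on $z$.

Take $m$ so large that $\rH^1((W/E)^\vee\otimes L^m)=0$ and that there are maps $\alpha_1,\dots,\alpha_n:E\to L^m$ on $X$ embedding $E$ as a subbundle. The $\alpha_i$ extend to maps $W\to L^m$ on $\tX$. We may assume that $\alpha_1$ is nonzero on $\ell$, and write $\alpha_i=h_i\alpha_1$ on $\ell$ with $h_i\in F$. For $w$ as in \eqref{near} and small $\varepsilon$, we have
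\[
\|\alpha_i(w)-h_i\alpha_1(w)\|_Y\le c\varepsilon\|w\|_Y,\qquad\|w\|_Y\le c\|\alpha_1(w)\|_Y,
\]
with $c$ independent of $w$ and $\varepsilon$. So the $h_i$ are rational by \ref{rational}. Thus $\ell$ is spanned by a rational section of $E$, and the line subbundle of $E$ determined by this section has the required fibres.
\end{proof}

\section{The vanishing theorem}\label{van}

\begin{para}
In \ref{unbounded} and \ref{sub}, $V$ is a $v$-bundle of rank $r$ with $\deg V>0$, and we keep the notation of \ref{point}. By \ref{serre}, there are an integer $m\ge1$ and a $\Pi$-stable lattice $\cV_0$ in $V$ such that $\cV_0\otimes\cL^m$ is generated by global sections. We call a lattice $\cV\supset\cV_0$ \emph{admissible} if $\cV\otimes\cL^m$ is generated by global sections and $\rH^1(\cV/\cV_0)$ is almost zero. Translates of admissible lattices are admissible. So are finite sums, by right exactness of $\rH^1$.
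\end{para}

\begin{prop}\label{unbounded}
There is no $A$ such that all admissible lattices lie in $p^{-A}\cV_0$.
\end{prop}

\begin{proof}
\emph{The energy.} Let $\cV$ be admissible and let $\XX$ be a model of level $H$ adapted to $\cV_0$ and $\cV$. Let $\cG$ be the bundle descending $\cV/p$, and put $d_\cV(Z)=\deg(\cG\otimes\cL^m|Z)$. This integer is nonnegative by global generation. Let $\varphi_\cV$ be the function attached to $\cV_0\subset\cV$ in \ref{adapted}. We set
\[
\mathrm{En}(\cV)=\frac1{n_H}\sum_Z\varphi_\cV(Z)\bigl(d_{\cV_0}(Z)+d_\cV(Z)\bigr).
\]
This does not depend on the model. Indeed, on a finer model of level $H'$ the degrees vanish on the contracted components. The components dominating $Z$ have the same value of $\varphi_\cV$ as $Z$, and their degrees over $Z$ add up to $n_{H'}/n_H$.

By \eqref{laplace} we have $d_\cV=d_{\cV_0}+\Delta\varphi_\cV$. Since $\Delta$ is symmetric, admissible lattices $\cV\subset\cV'$ satisfy
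\begin{equation}\label{variation}
\mathrm{En}(\cV')-\mathrm{En}(\cV)=\frac1{n_H}\sum_Z(\varphi_{\cV'}-\varphi_\cV)(Z)\bigl(d_\cV(Z)+d_{\cV'}(Z)\bigr).
\end{equation}
If $\cV\subset p^{-A}\cV_0$, then $\mathrm{En}(\cV)\le2rA\deg(V\otimes L^m)$. Fix a power $q$ of $p$ with $q\deg V>r(g-1)$, and put $\delta=1/q$. It suffices to find, for each admissible $\cV$, an admissible $\cV'\supset\cV$ with
\begin{equation}\label{gain}
\mathrm{En}(\cV')\ge\mathrm{En}(\cV)+\frac{\delta}{2(q+r)}.
\end{equation}

\emph{Sections modulo $p^\delta$.} Choose $\XX$ so fine that $\cG\otimes\cL^m$ is generated by global sections. Let $\cG^{(q)}$ be the pullback of $\cG$ by the absolute $q$-Frobenius of $\XX/p$. By \eqref{total} and Riemann--Roch,
\[
\chi(\XX_k,\cG^{(q)})=n_H\bigl(q\deg V-r(g-1)\bigr)\ge n_H.
\]
The cohomology of $\cG^{(q)}$ is computed, compatibly with base change, by a map between two finite free $\oo/p$-modules. Such a map can be diagonalized. Its kernel thus contains a free direct summand of the source of rank $n_H$. We obtain sections $\sigma_1,\dots,\sigma_{n_H}$ of $\cG^{(q)}$ on $\XX/p$ whose restrictions to $\XX_k$ are linearly independent. By \ref{facts}(d), on $\tX$ each $\sigma_i$ is the Frobenius pullback of a unique section $s_i\in\rH^0(\cV/p^\delta)$.

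\emph{Their support.} Let $S$ be the set of components on which some $\sigma_i$ is not identically zero. We claim that
\begin{equation}\label{mass}
n_H\le(q+r)\sum_{Z\in S}d_\cV(Z).
\end{equation}
If $d_\cV(Z)=0$, the globally generated bundle $\cG\otimes\cL^m|Z$ is trivial. Then $\cG^{(q)}|Z$ is a sum of copies of $\cL^{-mq}|Z$, and a section of it that vanishes at one point is zero. The curve $\XX_k$ is connected and has a component with $d_\cV(Z)>0$. So a section of $\cG^{(q)}$ on $\XX_k$ is determined by its restrictions to the components with $d_\cV(Z)>0$.

On such a component, $\cG^{(q)}$ embeds in $\cG^{(q)}\otimes\cL^{mq}$, which is globally generated of rank $r$ and degree $qd_\cV(Z)$. The latter bundle contains $\OO_Z^r$ with a cokernel of length $qd_\cV(Z)$. So $h^0(Z,\cG^{(q)})\le qd_\cV(Z)+r\le(q+r)d_\cV(Z)$. This proves \eqref{mass}.

\emph{The new lattice.} Put $\cV'=\cV+\sum_i\OO^+p^{-\delta/2}s_i$. The sheaf $\cV'/\cV$ is generated by global sections, so its $\rH^1$ is almost zero by \ref{facts}(c). By \ref{lift}(ii), the products of the $s_i$ with the generators $1,f^m$ of $\cL^m$ are congruent modulo $p^{\delta/2}$ to global sections of $\cV\otimes\cL^m$. So $\cV'\otimes\cL^m$ is generated by global sections, and $\cV'$ is admissible. On a finer model adapted to $\cV'$, we have $\varphi_{\cV'}-\varphi_\cV\ge\delta/2$ on every component dominating a component of $S$. All terms of \eqref{variation} are nonnegative, so \eqref{gain} follows from \eqref{mass}.
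\end{proof}

\begin{prop}\label{sub}
There is a nonzero sub-$v$-bundle $K\subset V$ with $\rH^1(K)=0$.
\end{prop}

\begin{proof}
We use the norms defined by $\cV_0$. For $z\in Y$, let $N_z\subset V_z$ be the union of the $\cV_z$ for $\cV$ admissible. It is an open submodule over the valuation ring. Let $K_z$ be the largest vector subspace contained in $N_z$. The seminorm defined by $N_z$ induces a norm on $V_z/K_z$, so the image of $N_z$ in $V_z/K_z$ is bounded. These objects are permuted by $\Pi$. Hence there is an $A\geq0$ such that, for all $z\in Y$,
\begin{equation}\label{bound}
K_z\subset N_z\subset K_z+p^{-A}\cV_{0,z}.
\end{equation}
Put $d=\dim K_z$. If $d=0$, then by \ref{max}(ii) the global sections of all the lattices $\cV\otimes\cL^m$, with $\cV$ admissible, form a bounded set. This contradicts \ref{unbounded}. So $d\ge1$.

\emph{The $K_z$ are the fibres of a sub-$v$-bundle.} Let $b\ge A$. Choose a $\Pi$-stable admissible lattice $\cV$ such that $\cV_z\supset p^{-b}(K_z\cap\cV_{0,z})$ for one, hence for all, $z\in Y$. Write $\cV_{0,z}=(K_z\cap\cV_{0,z})\oplus R$, and let $P$ be the projection of $\cV_z$ to $K_z$ along $R$. By \eqref{bound},
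\[
p^AP\subset\cV_z\subset P\oplus p^{-A}R,\qquad P\supset p^{-b}(K_z\cap\cV_{0,z}).
\]
Let $\nu$ be the norm of a generator of $\bigwedge^dP$. The first inclusion shows that $\bigwedge^d\cV_z$ contains an element of norm $|p|^{dA}\nu$. The last inclusion and the theory of elementary divisors show that the elements of $\bigwedge^{d-j}P$ have norm at most $|p|^{jb}\nu$. So every element of $\bigwedge^d\cV_z$ lies within $\max_{j\ge1}|p|^{j(b-A)}\nu=|p|^{b-A}\nu$ of the line $\ell_z=\bigwedge^dK_z$. By translation, this bound holds at all points of $Y$ with the same $\nu$.

The lattice $\bigwedge^d\cV\otimes\cL^{dm}$ in $W=\bigwedge^dV\otimes L^{dm}$ is generated by global sections. One of them has $\|w\|_Y\ge|p|^{dA}\nu$, and so satisfies \eqref{near} with $\varepsilon=|p|^{b-(d+1)A}$. As $b$ is arbitrary, \ref{line} gives a sub-$v$-bundle of rank one of $\bigwedge^dV$ with fibres $\ell_z$. It satisfies the Pl\"ucker equations on $Y$, hence everywhere by \ref{max}(ii). It is thus the determinant of a sub-$v$-bundle $K\subset V$ with fibres $K_z$.

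\emph{The bundle $K$ is acyclic.} For an admissible lattice $\cV$, put $\cK=\cV\cap K$, and let $\mathcal{Q}$ be the image of $\cV$ in $V/K$. Define $\cK_0$ and $\mathcal{Q}_0$ in the same way from $\cV_0$. The lattice $\mathcal{Q}\otimes\cL^m$ is generated by global sections. By \eqref{bound} and \ref{max}(ii), there is an integer $a$, independent of $\cV$, such that $p^a$ kills $\mathcal{Q}/\mathcal{Q}_0$. The exact sequence
\[
\rH^0(\mathcal{Q}/\mathcal{Q}_0)\to\rH^1(\cK/\cK_0)\to\rH^1(\cV/\cV_0)
\]
shows that $p^{a+1}$ kills $\rH^1(\cK/\cK_0)$.

By \ref{serre}, there is a $\Pi$-stable lattice $\cK_1\supset p^{-a-3}\cK_0$ in $K$ such that $\cK_1\otimes\cL^{m_1}$ is generated by global sections for some $m_1$. Choose $\cV$ to be $\Pi$-stable and so large that $\cK_z\supset\cK_{1,z}$ for all $z\in Y$. Put $\cK'=\cK+\cK_1$. Lemma \ref{away} applies to $\cK'/\cK$, which is a quotient of $\cK_1$. So $p^{a+2}$ kills $\rH^1(\cK'/\cK_0)$. Since $\cK_0\subset p^{a+3}\cK'$, we get
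\[
p^{a+2}\rH^1(\cK')\subset\operatorname{Im}\bigl(\rH^1(\cK_0)\to\rH^1(\cK')\bigr)\subset p^{a+3}\rH^1(\cK').
\]
By \ref{lift}(i), $\rH^1(\cK')$ is a torsion module. Hence $\rH^1(K)=\rH^1(\cK')[1/p]=0$.
\end{proof}

\begin{theorem}\label{vanishing}
Let $V$ be a positive $v$-bundle. Then $\rH^1(\tX,V)=0$, and $V$ is generated by finitely many global sections on $\tX$.
\end{theorem}

\begin{proof}
For $K$ as in \ref{sub}, the quotient $V/K$ is positive or zero. The vanishing follows by induction on the rank.

Take $H$ and $N$ as in \ref{smallN}, with $\varepsilon=\mu_{\min}(V)$. The $v$-bundles $V\otimes N^j$ on $X_H$ are positive for $j\ge-1$. The two generators of $N$ give exact sequences on $\tX$
\[
0\to V\otimes N^{j-1}\to(V\otimes N^j)^2\to V\otimes N^{j+1}\to0,
\]
which are exact on global sections for $j\ge0$. Hence $\rH^0(V)\otimes\rH^0(N^j)\to\rH^0(V\otimes N^j)$ is surjective for all $j\ge0$. For large $j$, the bundle $V\otimes N^j$ is generated by finitely many global sections (\ref{serre}). Therefore so is $V$.
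\end{proof}

\begin{coro}\label{cohomology}
The functor $\BB$ is exact on positive $v$-bundles. Let $V$ be a $v$-bundle with $\rH^1(\tX,V)=0$, for instance a positive one, and let $(E,\theta)$ be its Higgs bundle. Then
\begin{equation}\label{comp}
\rH^i_{\cont}(\Pi,\BB(V))\simeq\mathbb{H}^i(X,E\to E\otimes\Omega).
\end{equation}
In particular there is a Hodge--Tate exact sequence
\[
0\to\rH^1(X,\Ker\theta)\to\rH^1_{\cont}(\Pi,\BB(V))\to\rH^0(X,\Coker\theta)\to0.
\]
\end{coro}

\begin{proof}
Exactness follows from \ref{vanishing}. The \v{C}ech complex of $V$ for a finite affinoid perfectoid covering of $\tX$ is a resolution of $\BB(V)$ by Banach spaces. By the open mapping theorem, it stays exact when we pass to continuous maps from $\Pi^n$. So $V$ is acyclic on each $\tX\times\Pi^n$, and the Cartan--Leray spectral sequence gives $\rH^i_{\cont}(\Pi,\BB(V))=\rH^i(X_{\proet},V)$. Now apply \ref{simpson}. The last sequence comes from the canonical filtration of the Higgs complex.
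\end{proof}

\begin{coro}\label{converse}
Assertions \textnormal{(ii)} and \textnormal{(iii)} of Theorem \ref{A} hold.
\end{coro}

\begin{proof}
Suppose $\mu_{\max}(V)<0$. For a small level $H$ and a point $x\in X_H(\CC)$, the $v$-bundle $V^\vee(-x)$ on $X_H$ is positive. By \ref{vanishing}, $V$ embeds in a sum of copies of $\OO(-x)$ on $\tX$. The latter has no sections, because $\rH^0(\OO)=\CC$. This proves (ii).

If $\mu_{\max}(V)>0$, then $V$ has a nonzero positive subbundle, and so has sections. If $\mu_{\min}(V)<0$, then $V$ has a semistable quotient $Q$ of negative slope, and $\BB(Q)=0$. If $\rH^1(V)$ vanished, then $\rH^1(Q)$ would vanish too, and the Higgs complex of $Q$ would have no cohomology by \eqref{comp}. But its Euler characteristic is $(2-2g)\operatorname{rank}Q\neq0$.
\end{proof}

\section{Full faithfulness}\label{full}

We first express linear relations with coefficients in $\rH^0(X,\Omega)$ in terms of cocycles. We begin with a computation over the field $F$ of \ref{gauss}.

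\begin{lemma}\label{tate}
Let $c_i:\pi_1(\TT)\to\oo$ be finitely many continuous homomorphisms, and write $\HT(c_i)=\eta_i\dlog u$. Let $a_i\in\OO_{\mathbf{F}}$ be $G_F$-invariant modulo $p^M$. If the cocycle $\gamma\mapsto\sum c_i(\gamma)a_i$ is trivial in $\rH^1(G_F,\OO_{\mathbf{F}}/p^M)$, then $|\sum\eta_ia_i|\le|p|^{M-6}$.
\end{lemma}

\begin{proof}
By almost purity, the continuous cohomology of $G_F$ with coefficients in $\OO_{\mathbf{F}}$ or $\OO_{\mathbf{F}}/p^M$ is almost that of $\mathbb{Z}_p$ with coefficients in $\OO_{F_\infty}$ or $\OO_{F_\infty}/p^M$. The contribution of the summands $\OO_Fu^a$ with $a\neq0$ is killed by $\zeta_p-1$. So $p^2$ kills the kernel and cokernel of the map $\OO_F/p^M\to\rH^0(G_F,\OO_{\mathbf{F}}/p^M)$, and of the two maps
\[
\OO_F\to\rH^1_{\cont}(G_F,\OO_{\mathbf{F}}),\qquad\OO_F/p^M\to\rH^1(G_F,\OO_{\mathbf{F}}/p^M)
\]
given by $t\mapsto t[u]$. Thus $p^2c_i=\eta_i'[u]$ in $\rH^1_{\cont}(G_F,\OO_{\mathbf{F}})$ and $p^2a_i\equiv a_i'$ modulo $p^M$, with $\eta_i',a_i'\in\OO_F$. Inverting $p$ and using \ref{HT}, we find $\eta_i'=p^2\eta_i$. The hypothesis gives $\sum\eta_i'a_i'[u]=0$ modulo $p^M$. Hence $p^2\sum\eta_i'a_i'\equiv0$ modulo $p^M$, which is the assertion.
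\end{proof}

\begin{para}
Let $c_i:\Pi\to\oo$ be finitely many continuous homomorphisms, and put $\omega_i=\HT(c_i)$. Let $\Pi_n$ be the kernel of $\Pi\to\Pi^{\mathrm{ab}}/p^n$, so that $c_i(\Pi_n)\subset p^n\oo$. Let $\cW$ be a $\Pi$-stable lattice in a $v$-bundle $W$, and $t=(t_i)$ a family in $\rH^0(\cW)$. If a level $H\subset\Pi_n$ fixes the $t_i$ modulo $p^M$, we have a cocycle
\[
\xi_n(t):H\to\rH^0(\cW/p^M),\qquad\gamma\mapsto\sum_ip^{-n}c_i(\gamma)t_i.
\]
We call a cocycle $\xi:H\to\rH^0(\cW/p^M)$ \emph{locally trivial} if there are an open covering $(U_\alpha)$ of $X_H$ and sections $b_\alpha$ of $\cW/p^M$ over the preimages $\tU_\alpha$ such that $\gamma b_\alpha-b_\alpha=\xi(\gamma)$ for all $\gamma\in H$.
\end{para}

\begin{prop}\label{criterion}
The following conditions are equivalent.

\textnormal{(a)} We have $\sum_it_i\otimes\omega_i=0$ in $\rH^0(W\otimes\Omega)$.

\textnormal{(b)} There is an integer $\kappa\geq0$ such that, for every $M$, every sufficiently small level $H_0$ and every $n$, the cocycle $p^\kappa\xi_n(t)$ on $H=H_0\cap\Pi_n$ is locally trivial modulo $p^M$.
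\end{prop}

\begin{proof}
(a)$\Rightarrow$(b). After adding pairs $(c_i,t_i)$ with $t_i=0$, we may assume that the $\omega_i$ generate $\Omega$. Cover $X$ by finitely many affinoids $U$, on each of which some $\omega_j$ is a generator. Put $h_i=\omega_i/\omega_j\in\OO(U)$. The class of $c_i-h_ic_j$ in $\rH^1(U_{\proet},\widehat\OO)$ is zero by \ref{HT}. So there are functions $z_i$ on the preimage of $U$ in $\tX$ with
\[
\gamma z_i-z_i=c_i(\gamma)-h_ic_j(\gamma)\qquad(\gamma\in\Pi).
\]
Choose $\kappa\ge3$ such that all the functions $p^{\kappa-3}h_i$, on all the $U$, are integral. Let $H_0$ fix the $t_i$ modulo $p^M$. The functions $p^{\kappa-n}z_i$ are $H$-invariant modulo $p^3\OO^+$.

Let $x$ be a point of $X_H$ above $U$. We apply Ax's lemma over the completed residue field at the rank one generization of $x$. It gives functions $g_i$ on a neighbourhood of $x$ such that $z_i'=p^{\kappa-n}z_i-g_i$ has absolute value at most $|p|$ above this generization. The locus where the $z_i'$ are integral is then an $H$-stable open containing the fibre above $x$. It is thus the preimage of a neighbourhood of $x$. On it, $b=\sum z_i't_i$ satisfies
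\[
\gamma b-b\equiv p^{\kappa-n}\sum_ic_i(\gamma)t_i-p^{\kappa-n}c_j(\gamma)\sum_ih_it_i\pmod{p^M}
\]
for $\gamma\in H$. The last sum is zero by (a).

(b)$\Rightarrow$(a). By \ref{facts}(e), it suffices to prove the relation at a point $x\in\tX(\CC)$. Choose a closed disc $D=\{|\tau|\le1\}\subset X$ centred at the image of $x$, and a basis $(e_j)$ of $\cW$ on a standard neighbourhood of $x$ lying above $D$. Write $t_i=\sum_ja_{ij}e_j$ and put $f_j=\sum_ia_{ij}\,\omega_i/d\tau$. We must show that $f_j(x)=0$. Let $c\ge1$ bound the functions $\omega_i/d\tau$ on $D$.

Fix $M$. Take $H_0$ as in (b), so small that it preserves the neighbourhood and fixes the $e_j$ and $t_i$ modulo $p^M$. Then $H_0$ fixes the $a_{ij}$ modulo $p^M$.

Put $D_n=\{|\tau|\le|p|^{n+2}\}$. Every $\mu_{p^n}$-torsor on $D$ is the Kummer torsor of a unit $1+\tau h$ with $h\in\oo\langle\tau\rangle$, and such a unit is a $p^n$-th power on $D_n$. So $X_{\Pi_n}\to X$ splits over $D_n$. For large $n$ the same is true of $X_{H_0}\to X$. Hence $D_n$ lifts to a disc in $X_H$ through the image of $x$. Give it the coordinate $u=p^{-n-2}\tau$, and let $z_n\in\tX$ be a point above its Gauss point.

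The restriction of $p^{-n}c_i$ to this disc has Hodge--Tate image $p^2u(\omega_i/d\tau)\dlog u$. Evaluating the local trivializations of (b) at $z_n$, and applying \ref{tate} to the elements $p^\kappa a_{ij}(z_n)$, we obtain
\[
|f_j(z_n)|\le|p|^{M-\kappa-8}.
\]
The function $\max(|f_j|,c|p|^M)$ is $H_0$-invariant and is constant near $x$. For large $n$ it therefore takes the same value at $z_n$ and at $x$. So $|f_j(x)|\le\max(|p|^{M-\kappa-8},c|p|^M)$. As $M$ is arbitrary, $f_j(x)=0$.
\end{proof}

\begin{prop}\label{relations}
Let $V$ and $V'$ be $v$-bundles, with $V$ generated by global sections on $\tX$. Let $\Lambda:\BB(V)\to\BB(V')$ be a continuous $\Pi$-equivariant $\CC$-linear map. If $s_i\in\BB(V)$ and $\omega_i\in\rH^0(X,\Omega)$ satisfy $\sum s_i\otimes\omega_i=0$, then $\sum\Lambda s_i\otimes\omega_i=0$.
\end{prop}

\begin{proof}
After scaling, $\omega_i=\HT(c_i)$ with $c_i:\Pi\to\oo$. Choose a $\Pi$-stable lattice $\cV$ that contains the $s_i$ and is generated by global sections $e_1,\dots,e_N$. Choose a $\Pi$-stable lattice $\cV'$ with $\Lambda(\rH^0(\cV))\subset\rH^0(\cV')$. Let $\kappa$ be given by \ref{criterion} for $s=(s_i)$. Let $M$, $n$ and $H=H_0\cap\Pi_n$ be as in \ref{criterion}(b), where $H_0$ also fixes the $e_j$ modulo $p^M$. Then $H_0$ fixes the $\Lambda s_i$ and $\Lambda e_j$ modulo $p^M$. By \ref{criterion}, it suffices to show that $p^{\kappa+2}\xi_n(\Lambda s)$ is locally trivial.

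Let $(U_\alpha,b_\alpha)$ be a local trivialization of $p^\kappa\xi_n(s)$. Let $\cF$ and $\mathcal{A}$ be the sheaves on $X_H$ of $H$-invariant sections of $\cV/p^M$ and of $\OO^+/p^M$. The differences $b_\alpha-b_\beta$ form a \v{C}ech cocycle with values in $\cF$. The map $\mathcal{A}^N\to\cF$ defined by the $e_j$ is surjective. Indeed, locally on $X_H$ some of the $e_j$ form a basis of $\cV$, and the coordinates of an invariant section in an invariant basis are invariant. By right exactness of $\rH^1(X_H,-)$, we may refine the covering and change the $b_\alpha$ by invariant sections so that
\[
b_\alpha-b_\beta=\sum_ja_{j\alpha\beta}e_j,
\]
where each $(a_{j\alpha\beta})$ is a \v{C}ech cocycle with values in $\mathcal{A}$.

Since $p$ kills $\rH^1(\tX,\OO^+/p^M)$, we can write $pa_{j\alpha\beta}=f_{j\alpha}-f_{j\beta}$ with sections $f_{j\alpha}$ of $\OO^+/p^M$ on $\tU_\alpha$. For $\gamma\in H$, the sections $\gamma f_{j\alpha}-f_{j\alpha}$ glue to a constant $c_j'(\gamma)\in\oo/p^M$. The sections $pb_\alpha-\sum_jf_{j\alpha}e_j$ glue to a global section of $\cV/p^M$. By \ref{lift}(ii), its product with $p$ lifts to some $b\in\rH^0(\cV)$. For $\gamma\in H$ we have
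\[
\gamma b-b\equiv p^{\kappa+2}\sum_ip^{-n}c_i(\gamma)s_i-p\sum_jc_j'(\gamma)e_j\pmod{p^M\rH^0(\cV)}.
\]
This congruence only involves global sections and constants, so we may apply $\Lambda$ to it. It follows that the sections $b_\alpha'=\Lambda b+p\sum_jf_{j\alpha}\Lambda e_j$ of $\cV'/p^M$ satisfy $\gamma b'_\alpha-b'_\alpha=p^{\kappa+2}\xi_n(\Lambda s)(\gamma)$.
\end{proof}

\begin{lemma}\label{syzygy}
Let $X'$ be a non-hyperelliptic curve of genus $g'\ge3$ over $\CC$, and let $x\in X'(\CC)$. Let $\omega_1,\dots,\omega_{g'}$ be a basis of $\rH^0(X',\Omega^1_{X'})$ such that $\omega_2,\dots,\omega_{g'}$ vanish at $x$, and let $R$ be the kernel of the resulting map $\OO^{g'}\to\Omega^1_{X'}$. Then the first coordinate induces an exact sequence
\[
0\to R'\to R\to\OO(-x)\to0,\qquad\textnormal{with}\quad\mu_{\min}(R')\ge-3.
\]
\end{lemma}

\begin{proof}
The forms $\omega_2,\dots,\omega_{g'}$ generate $\Omega^1_{X'}(-x)$, because $X'$ is not hyperelliptic. This gives the sequence. The bundle $R$ has slope $-2$, and it is semistable by a theorem of Paranjape and Ramanan \cite{PR}. A quotient $Q$ of $R'$ of rank $d\ge1$ gives a quotient of $R$ of rank $d+1$ and degree $\deg Q-1$. So $\deg Q\ge-2d-1\ge-3d$.
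\end{proof}

\begin{theorem}\label{ff}
Let $V$ be a positive $v$-bundle and $V'$ any $v$-bundle. Then the map
\[
\Hom(V,V')\to\Hom_{\Pi,\cont}(\BB(V),\BB(V'))
\]
is bijective.
\end{theorem}

\begin{proof}
The map is injective because $V$ is generated by $\BB(V)$. Let $\Lambda$ be an element of the target. Fix $x\in\tX(\CC)$, with image $x_H$ in $X_H$, and put $\lambda(s)=(\Lambda s)(x)$. We shall prove that
\begin{equation}\label{pointwise}
s(x)=0\quad\Longrightarrow\quad\lambda(s)=0.
\end{equation}

We only consider levels $H$ such that $n_H\mu_{\min}(V)>4$ and $\Pi/H$ is not killed by $2$. The curve $X_H$ is then not hyperelliptic. Otherwise each element of $\Pi/H$ would have a fixed point on the quotient $\mathbb{P}^1$, so its square would have a fixed point on $X_H$ and would be trivial.

\emph{The map $\lambda$ kills $\rH^0(V(-x_H))$.} Apply \ref{syzygy} to $(X_H,x_H)$. Both $V(-4x_H)$ and $R'(4x_H)$ are positive on $X_H$. By \ref{vanishing}, $R'\otimes V$ is a quotient on $\tX$ of a sum of copies of $R'(4x_H)$, and so $\rH^1(R'\otimes V)=0$. Hence every $s_1\in\rH^0(V(-x_H))$ lifts to $\rH^0(R\otimes V)$, that is, it occurs in a relation $\sum s_i\otimes\omega_i=0$. Proposition \ref{relations}, applied to $X_H$, gives $\sum\Lambda s_i\otimes\omega_i=0$. Only $\omega_1$ is nonzero at $x$, so $\lambda(s_1)=0$.

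\emph{Proof of \eqref{pointwise}.} Choose a standard neighbourhood $\tU$ of $x$ on which $V$ is free. We take it to be the preimage of an affinoid $U\subset X_H$ on which $x_H$ has an equation $\tau$. Since $\rH^1(V(-x_H))=0$, the map of Banach spaces
\[
\BB(V)\oplus V(\tU)\to V(\tU),\qquad(s,w)\mapsto s+\tau w,
\]
is surjective, hence open. By the previous step, the formula $\widetilde\lambda(s+\tau w)=\lambda(s)$ defines a continuous linear map $\widetilde\lambda:V(\tU)\to V'_x$.

Let $H'\subset H$ be a level, $h$ a function on $U\times_{X_H}X_{H'}$ vanishing at $x_{H'}$, and $w\in V(\tU)$. Write $hw=s+\tau w'$. Then $s\in\rH^0(V(-x_{H'}))$, so $\widetilde\lambda(hw)=\lambda(s)=0$. Such functions $h$ are dense in the maximal ideal of $x$ in $\OO(\tU)$. So $\widetilde\lambda$ kills every section that vanishes at $x$, which proves \eqref{pointwise}.

\emph{Conclusion.} Locally on $\tX$, choose global sections $s_1,\dots,s_r$ that form a basis of $V$, and define an $\OO$-linear map $\phi:V\to V'$ by $\phi(s_i)=\Lambda s_i$. For $s\in\BB(V)$, the sections $\phi(s)$ and $\Lambda s$ agree at all $\CC$-points by \eqref{pointwise}. They are therefore equal. Hence the local maps $\phi$ glue to an equivariant morphism $V\to V'$, which induces $\Lambda$.
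\end{proof}

\section{Semistability and reduction}\label{red}

\begin{para}\label{defect}
For a vector bundle $G$ on a smooth projective curve over $k$, put
\[
\mu^\infty_{\min}(G)=\lim_{n}p^{-n}\mu_{\min}(\mathrm{Fr}^{n*}G).
\]
This number is at most $\mu_{\min}(G)$, and it equals $\mu(G)$ if and only if $G$ is strongly semistable. It is nonnegative if $G$ is globally generated. Pullback by a finite morphism multiplies it by the degree (cf.\ \cite{Lan}).

A \emph{reduction} of a nonzero $v$-bundle $V$ is a bundle $\cG|\XX_k$ obtained from a lattice in $V$ and an adapted model $\XX$ of some level $H$ (\ref{adapted}). Its \emph{instability} is
\[
\frac1{n_H}\sum_Z\bigl(\mu(\cG|Z)-\mu^\infty_{\min}(\cG|Z)\bigr)=\mu(V)-\frac1{n_H}\sum_Z\mu^\infty_{\min}(\cG|Z).
\]
It does not change when the model is refined. If $V$ is a vector bundle on $X$, then on sufficiently fine models these reductions are the special fibres of integral models of $V|X_H$, as in \cite{DW}.
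\end{para}

\begin{theorem}\label{approx}
The infimum of the instabilities of the reductions of $V$ is $\mu(V)-\mu_{\min}(V)$. In particular it is zero if and only if $V$ is semistable.
\end{theorem}

\begin{proof}
Let $Q$ be a quotient of $V$ of slope $\mu_{\min}(V)$. A lattice in $V$ induces a lattice in $Q$. On a fine model, the reduction $\mathcal{Q}$ of the latter is a quotient of $\cG$. So $\mu(\mathcal{Q}|Z)\ge\mu^\infty_{\min}(\cG|Z)$ for all $Z$. Summing over $Z$, we see that the instability is at least $\mu(V)-\mu_{\min}(V)$.

Conversely, let $\nu<\mu_{\min}(V)$ be rational. Choose a level $H$ and a line bundle $N$ on $X_H$ of degree $\nu n_H$, with a lattice $\cN$. By \ref{vanishing} there is a lattice $\cV$ in $V$ such that $\cV\otimes\cN^{-1}$ is generated by global sections. On a fine model we then have $\mu^\infty_{\min}(\cG|Z)\ge\deg(\cN|Z)$ for all $Z$. So this reduction has instability at most $\mu(V)-\nu$.
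\end{proof}

\begin{prop}\label{quotient}
Let $E$ be an ample vector bundle on $X$. Then $E$ is a quotient of a vector bundle on $X$ whose $v$-bundle comes from a finite-dimensional continuous representation of $\Pi$.
\end{prop}

\begin{proof}
The bundle $E$ is positive, since its quotients are ample. By \ref{vanishing} and \ref{adapted}, there are a model $\XX$ of level $H$, a vector bundle $\mathcal{E}$ on $\XX$ extending $E|X_H$, and an exact sequence
\[
0\to\cK_1\to(\OO_\XX/p)^n\to\mathcal{E}/p\to0.
\]
Since $\XX$ is a curve, $\cK_1$ lifts to a vector bundle on $\XX$, and the class of this extension lifts as well. We obtain a surjection $\cF\to\mathcal{E}$, where $\cF$ is a vector bundle of rank $n$ on $\XX$ that is trivial modulo $p$. By \ref{lift}(ii), $\cF$ is free on $\tX$.

Let $E'$ be the direct image on $X$ of the generic fibre of $\cF$. It maps onto $E$ by the trace. On $\tX$ it is a sum of translates of $\cF[1/p]$, so it is free. As $\rH^0(\OO)=\CC$, the $v$-bundle $E'$ comes from the finite-dimensional representation $\BB(E')$.
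\end{proof}

\end{document}
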